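# Factors of lattice actions on homogeneous spaces, without relatively invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Furman, Gorodnik and Weiss proved that a measurable map on $G/H$, equivariant under a lattice, is algebraic provided its target is an algebraic $G$-variety or the map is relatively probability measure preserving. We remove both provisos when $H$ contains an ergodic copy of $\mathrm{SL}_2$: every equivariant map to an arbitrary Borel space is a projection $G/H\to G/L$ followed by a countable-to-one map. For a lattice in $\mathrm{SL}_n(\mathbb R)$ acting on $\mathbb R^n$, $n\ge3$, we also determine the countable-to-one part, and so classify all measurable factors.

## 1. Introduction

Let $G$ be an $S$-algebraic group, that is, a finite product of groups of points of linear algebraic groups over local fields of characteristic zero. Let $\Gamma<G$ be a lattice and $H<G$ a closed subgroup. Give $G/H$ the Haar measure class.

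A *$\Gamma$-map* is a Borel map $p:G/H\to Y$ to a standard Borel $\Gamma$-space such that $p(\gamma x)=\gamma p(x)$ for all $\gamma\in\Gamma$ and almost all $x$. Describing the fibres of all $\Gamma$-maps is the same as describing all measurable factors of $\Gamma\curvearrowright G/H$, or all $\Gamma$-invariant sub-$\sigma$-algebras modulo null sets.

### Known results

Suppose that $H$ is $S$-algebraic without compact algebraic quotients, and that $\Gamma$ is ergodic on $G/H$. Bader, Furman, Gorodnik and Weiss [BFGW] prove the following.

* If $Y$ is an algebraic $G$-variety, every $\Gamma$-map $G/H\to Y$ is a $G$-map.
* If $p$ is *relatively p.m.p.*, meaning that the measure class disintegrates into a $\Gamma$-equivariant family of probability measures on the fibres, then $p$ is a projection $G/H\to G/L$ with $L/H$ compact.

Their work extends that of Shalom–Steger [SS] and Furman [F]. In the basic example $G/H=\mathbb R^n\setminus\{0\}$, these results say that the only relatively p.m.p. factors are $\mathbb R^n$ and $\mathbb R^n/\{\pm1\}$.

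With no assumption on $p$ or $Y$, Margulis' factor theorem [M] classifies the factors when $G$ is semisimple of higher rank, $\Gamma$ is irreducible and $H$ is parabolic. Its extensions, such as [NZ], [BS] and [LW], also concern boundaries. The factors of the probability measure preserving action $\mathrm{SL}_n(\mathbb Z)\curvearrowright\mathbb T^n$ are known as well [W, Example 5.9]. To my knowledge, arbitrary factors have not been described for $\mathbb R^n$, or for spaces such as $\mathrm{SL}_2(\mathbb C)/\mathrm{SL}_2(\mathbb R)$.

### New results

By restriction of scalars, write $G=\prod_{v\in S}G_v$, where $S$ is a finite set of places of $\mathbb Q$ and $G_v$ is the group of points of a linear algebraic $\mathbb Q_v$-group. Our hypothesis is the following.

**(E)** There are algebraic homomorphisms $\rho_v:\mathrm{SL}_2(\mathbb Q_v)\to G_v$, some possibly trivial, such that $\prod_v\rho_v(\mathrm{SL}_2(\mathbb Q_v))$ lies in $H$ and acts ergodically on $\Gamma\backslash G$.

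Suppose $G$ is semisimple and simply connected without compact factors, and $\Gamma$ is irreducible. Then (E) holds for **every non-amenable $S$-algebraic subgroup** $H$, by the Jacobson–Morozov and Howe–Moore theorems.

Call a map *essentially countable-to-one* if some conull set is a countable union of Borel sets on each of which the map is injective.

**Theorem A.** *Let $H<G$ be a closed subgroup satisfying (E), and let $p:G/H\to Y$ be any $\Gamma$-map. Then there is a closed subgroup $L\supset H$ such that $p$ agrees almost everywhere with a composition*
$$G/H\longrightarrow G/L\xrightarrow{\ \bar p\ }Y,$$
*where the first map is the projection and $\bar p$ is essentially countable-to-one.*

There is no assumption on $Y$, on measures on the fibres, or on the rank of $G$. For example, take any lattice acting on $\mathrm{SL}_2(\mathbb C)/\mathrm{SL}_2(\mathbb R)$, or on $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(a,b)$ with $a+b=n\ge3$ and $ab>0$. Since $\operatorname{Lie}H$ is a maximal subalgebra, every $\Gamma$-map is essentially constant or essentially countable-to-one.

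Hypothesis (E) cannot be replaced by the hypotheses of [BFGW], as we show in Section 6. The countable fibres cannot be removed either, as the $\mathrm{SL}_n(\mathbb Z)$-map $\mathbb R^n\to\mathbb T^n$ shows. For $\mathbb R^n$ we determine them completely. A *dilation* is a map $x\mapsto ax+b$ with $a\in\mathbb R^\times$ and $b\in\mathbb R^n$.

**Theorem B.** *Let $n\ge3$, let $\Gamma<\mathrm{SL}_n(\mathbb R)$ be any lattice, and let $p:\mathbb R^n\to Y$ be any $\Gamma$-map. On a conull set, the relation $p(x)=p(x')$ is one of the following:*

1. *the relation that identifies all points;*
2. *$x'\in Cx$, for a closed subgroup $C<\mathbb R^\times$;*
3. *$x'\in x+\Lambda$, for a $\Gamma$-invariant lattice $\Lambda<\mathbb R^n$;*
4. *$x'\in(x+\Lambda)\cup(c-x+\Lambda)$, for such a lattice $\Lambda$ and a $\Gamma$-fixed point $c$ of $\mathbb R^n/\Lambda$.*

*All of these occur. Moreover, if $p':\mathbb R^n\to Y$ is another $\Gamma$-map, and the images of the Lebesgue measure class under $p$ and $p'$ are not mutually singular, then $p=p'\circ d$ almost everywhere for some dilation $d$.*

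**Corollary C.** *Let $n\geq3$. If $\Gamma$ is not conjugate in $\mathrm{GL}_n(\mathbb R)$ to a subgroup of $\mathrm{SL}_n(\mathbb Z)$, for example if $\Gamma$ is cocompact, then every $\Gamma$-invariant sub-$\sigma$-algebra of $\mathbb R^n$ is $\mathrm{SL}_n(\mathbb R)$-invariant modulo null sets. For $\Gamma=\mathrm{SL}_n(\mathbb Z)$, the only further factors are the tori $\mathbb R^n/t\mathbb Z^n$, $t>0$, and their quotients by $\pm1$.*

### Method

The arguments of [BFGW] start from an invariant probability measure. A general factor supplies no such measure on pairs of points with the same image, so we have to construct one.

For Theorem A we apply Ratner's polynomial drift to the relation $p(x)=p(x')$ itself. The use of an $\mathrm{SL}_2$-invariant complement follows Einsiedler [E].

For Theorem B the two points may be far apart. We average along a unipotent subgroup fixing both and apply Ratner's equidistribution theorem. As $p$ is only measurable, we must show that the averages do not concentrate on small sets. The ergodic theorem does not give this, because the direction of the flow depends on the second point. We use instead a maximal inequality over all directions of horocycles (Proposition 3.2).

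**Conventions.** We identify $Y$ with a Borel subset of $[0,1]$. After adding a fixed point to $Y$ and sending an invariant null set to it, we may assume that $\Gamma$-maps are equivariant everywhere. We write $X=\Gamma\backslash G$ and $\mu$ for its invariant probability measure. Haar measure on $G$ is normalized compatibly with $\mu$.

## 2. Proof of Theorem A

Regard $p$ as a function on $G$ and put
$$L=\{l\in G:\ p(gl)=p(g)\text{ for a.e. }g\}.$$
This is a subgroup containing $H$. It is closed because translation is continuous on $L^1_{\rm loc}(G)$. By [Z, B.5] and the convention above, we may assume $p(\gamma gl)=\gamma p(g)$ for all $\gamma\in\Gamma$, $g\in G$ and $l\in L$. We must show that the induced map $\bar p$ on $G/L$ is essentially countable-to-one.

### Preliminaries

The Borel set
$$\mathcal R=\{(\Gamma g,q)\in X\times G:\ p(gq)=p(g)\}$$
is well defined, and
$$(z,q)\in\mathcal R\iff(zl,\,l^{-1}ql')\in\mathcal R\qquad(l,l'\in L).\tag{2.1}$$

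By Lusin's theorem, $p$ is continuous on the complement of an open subset of $G$ of measure less than $1/4$. Choose a compact set $X_0\subset X$ that avoids the image of this open set and has $\mu(X_0)>1/2$. Then
$$\mathcal R_0=\{(z,q)\in\mathcal R:\ z\in X_0,\ zq\in X_0\}$$
is closed in $X\times G$.

Near the identity, the closed subgroup $L$ is a product of Lie subgroups of the $G_v$ [R3, Proposition 1.5]. Let $\mathfrak l=\bigoplus\mathfrak l_v$ be its Lie algebra. Each $\mathfrak l_v$ is invariant under $\rho_v(\mathrm{SL}_2(\mathbb Q_v))$, so it has an invariant complement $\mathfrak w_v$ in $\operatorname{Lie}G_v$. Put $\mathfrak w=\bigoplus\mathfrak w_v$, with the maximum of fixed norms on the summands. Fix $\varepsilon>0$ so small that $\exp w$ is defined and
$$\exp w\notin L\qquad\text{for all }w\in\mathfrak w\text{ with }0<|w|\le\varepsilon.\tag{2.2}$$

For $t\in\prod_v\mathbb Q_v$ put $u(t)=\prod_v\rho_v\begin{pmatrix}1&t_v\\0&1\end{pmatrix}$, and let $U=\{u(t)\}\subset L$. By (E) and the Mautner phenomenon for $\mathrm{SL}_2$, the group $U$ is ergodic on $X$.

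Let $I=\prod_v\{|s_v|\le1\}$, with normalized Haar measure $ds$. Fix $c_v\in\mathbb Q_v$ with $|c_v|>1$. For $m\in\mathbb N^S$ write $c^ms=(c_v^{m_v}s_v)_v$. For every bounded Borel function $f$ on $X$,
$$\int_I f(z\,u(c^ms))\,ds\longrightarrow\int f\,d\mu\quad\text{for a.e. }z,\quad\text{as }\min_v m_v\to\infty.\tag{2.3}$$

Indeed, at a single place the averages converge almost everywhere to the conditional expectation on the invariant functions. This is Birkhoff's theorem at the real place and the reverse martingale theorem at a finite place. One then iterates over the places: if $f_j\to f_\infty$ boundedly almost everywhere, bound the error by $\sup_{j\ge j_0}|f_j-f_\infty|$, apply the one-place theorem to this function, and let $j_0\to\infty$. The conditional expectations commute, and by ergodicity their product is $f\mapsto\int f\,d\mu$.

### No small transverse displacements

**Lemma 2.1.** *For each $\delta>0$ there are a Borel set $X_1\subset X$ with $\mu(X_1)>1-\delta$ and a number $\varepsilon_1>0$ with the following property. If $w\in\mathfrak w$, $|w|<\varepsilon_1$, both $z$ and $z\exp w$ lie in $X_1$, and $(z,\exp w)\in\mathcal R$, then $w=0$.*

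*Proof.* By Egorov's theorem, choose $X_1$ so that the convergence in (2.3) is uniform on $X_1$ for $f=1_{X_0}$, and for each $f$ in a countable dense subset of $C_c(X)$. Suppose the lemma fails. Then there are $w_i\to0$ in $\mathfrak w$ with $0<|w_i|\le\varepsilon$, and points $z_i$, such that
$$z_i,\ z_i\exp w_i\in X_1,\qquad(z_i,\exp w_i)\in\mathcal R.$$

*Step 1: choice of scales.* We arrange that, for some $m_i\in\mathbb N^S$ with $\min_v m_{i,v}\to\infty$, the polynomial maps
$$P_i(s)=\operatorname{Ad}(u(-c^{m_i}s))\,w_i\in\mathfrak w$$
are bounded by $\varepsilon$ on $I$ and converge to a nonzero polynomial map $P$.

If some $w_i$ is fixed by $U$, replace the sequence $(z_i,w_i)$ by the corresponding constant sequence and take $m_{i,v}=i$.

Otherwise, pass to a subsequence along which the nonempty set
$$S'=\{v:\ w_{i,v}\text{ is not fixed by }U\}$$
does not depend on $i$. For $v\notin S'$ take $m_{i,v}=i$. For $v\in S'$, the polynomial $t_v\mapsto\operatorname{Ad}(u(-t))w_{i,v}$ is nonconstant. Let $m_{i,v}$ be the largest integer for which the $v$-component of $P_i$ is bounded by $\varepsilon$ on $I$. Since $w_i\to0$, we have $m_{i,v}\to\infty$.

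The degrees of these polynomials are bounded. By maximality of $m_{i,v}$ and equivalence of norms, $\sup_I|P_i|$ is bounded away from zero. A subsequence therefore converges to some $P\ne0$.

In both cases $P(s)\neq0$ for almost every $s\in I$. Hence by (2.2),
$$\exp P(s)\notin L\quad\text{for a.e. }s\in I.\tag{2.4}$$
Also $\operatorname{Ad}(u(-t))P_i(s)=P_i(s+c^{-m_i}t)$. Passing to the limit, we see that $\exp P(s)$ commutes with $U$.

*Step 2: the limit measure.* Let $\omega_i$ be the image of $ds$ under the map
$$s\mapsto(z_iu(c^{m_i}s),\,s)\in X\times I.$$
Since $z_i\in X_1$, the first marginals converge to $\mu$. So the sequence is tight, and any limit $\omega$ has marginals $\mu$ and $ds$. The substitution $s\mapsto s+c^{-m_i}t$ shows that $\omega$ is invariant under $U$ acting on the first coordinate. For Borel $J\subset I$, the measure $\omega(\,\cdot\times J)$ is $U$-invariant and dominated by $\mu$, so it is a multiple of $\mu$. Thus $\omega_i\to\mu\otimes ds$.

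*Step 3: new invariance.* By (2.1), $(z_iu(c^{m_i}s),\exp P_i(s))\in\mathcal R$ for all $s\in I$. Moreover,
$$z_iu(c^{m_i}s)\exp P_i(s)=(z_i\exp w_i)\,u(c^{m_i}s).$$
Both $z_i$ and $z_i\exp w_i$ lie in $X_1$. So the pair belongs to $\mathcal R_0$ for a set of $s$ of measure at least $2\mu(X_0)-1-o(1)$. As $\mathcal R_0$ is closed and $P_i\to P$ uniformly on $I$,
$$(\mu\otimes ds)\{(z,s):(z,\exp P(s))\in\mathcal R_0\}\ge2\mu(X_0)-1>0.$$

Thus, for a set of $s$ of positive measure, the set $\{z:(z,\exp P(s))\in\mathcal R\}$ has positive measure. It is $U$-invariant by (2.1), because $\exp P(s)$ commutes with $U$. So it is conull, which means that $\exp P(s)\in L$. This contradicts (2.4). ∎

### End of the proof

By the inverse function theorem at each place, every $q$ near $e$ can be written as $q=\exp(w(q))\,b(q)^{-1}$. Here $w(q)\in\mathfrak w$ and $b(q)\in L$ depend analytically on $q$, with $w(e)=0$ and $b(e)=e$.

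Use exponential coordinates on $L$ near $e$. Let $\Omega$ be a product of small closed balls, and let $m_L$ be additive Haar measure in these coordinates, normalized by $m_L(\Omega)=1$. For $q$ near $e$ and $l\in\Omega$, put $\tau_q(l)=l\,b(l^{-1}ql)$. Then
$$q\,\tau_q(l)=l\exp\big(w(l^{-1}ql)\big).\tag{2.5}$$

The map $\tau_q(l)$ is analytic in $(q,l)$ at each place, and $\tau_e$ is the identity. So, as $q\to e$, the map $\tau_q-\mathrm{id}$ tends to zero on $\Omega$, uniformly and in Lipschitz constant. Fix a neighbourhood of $\Omega$ of measure less than $4/3$. For all $q$ close enough to $e$, the map $\tau_q$ sends $\Omega$ into this neighbourhood, and sends sets of measure at least $3/4$ to sets of measure at least $2/3$. Consequently, for Borel sets $A,A'\subset\Omega$,
$$m_L(A),\,m_L(A')\ge\tfrac34\quad\Longrightarrow\quad\tau_q(A)\cap A'\ne\emptyset.\tag{2.6}$$

Take $X_1$ from Lemma 2.1 and put
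$$X_2=\{z:\ m_L\{l\in\Omega: zl\in X_1\}\ge3/4\}.$$
Markov's inequality gives $\mu(X_2)\ge1-4\delta$.

Suppose that $z,zq\in X_2$ and $(z,q)\in\mathcal R$, with $q$ in a sufficiently small neighbourhood $\mathcal O$ of $e$. By (2.6) there is $l\in\Omega$ with $zl\in X_1$ and $zq\tau_q(l)\in X_1$. By (2.1), (2.5) and Lemma 2.1, $w(l^{-1}ql)=0$. Hence $q\in L$.

Up to a null set, the preimage of $X_2$ in $G$ is a countable union of compact sets $C$ with $C^{-1}C\subset\mathcal O$. We have just shown that $\bar p$ is injective on the image of each such $C$ in $G/L$. Letting $\delta\to0$ along a sequence proves Theorem A. ∎

## 3. A maximal inequality over directions of horocycles

Let $G_0=\mathrm{SL}_2(\mathbb R)$ act on the upper half-plane. Put
$$K=\mathrm{SO}(2),\qquad u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad B_r=\{s\in G_0:d(s\cdot i,i)\le r\}.$$
Normalize Haar measure to project to hyperbolic area, so that $|B_r|=2\pi(\cosh r-1)$.

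In this section $G_0$ acts on the right on a standard probability space $(X,\mu)$, preserving $\mu$. We assume that the representation on $L^2_0(X)$, the functions of mean zero, is *tempered*, that is, weakly contained in the regular representation. Write
$$M_rf(z)=\frac1{|B_r|}\int_{B_r}f(zs)\,ds.$$
All implied constants are absolute.

The $L^2_0$ bound for $M_r$ given by temperedness is of order $re^{-r/2}$. Interpolating this with $L^\infty$, as in the spectral transfer method [N], loses a power of $r$, which we cannot afford. We therefore interpolate successive differences.

**Lemma 3.1.** *For integers $r\ge1$ we have $\|M_rf-\int f\|_4\ll e^{-r/4}\|f\|_4$.*

*Proof.* Let $\kappa_j=(\cosh j)^{-1/2}1_{B_j}$ for $j\ge1$, and let $\kappa_0=0$. In the regular representation, the operator norm of a compactly supported bi-$K$-invariant function is the supremum of the modulus of its spherical (Selberg) transform over real spectral parameters. The standard formula for this transform [I, §1.8] gives
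$$\widehat\kappa_j(\lambda)=2\sqrt2\int_{-j}^j\Big(1-\frac{\cosh u}{\cosh j}\Big)^{1/2}e^{i\lambda u}\,du.$$
Replacing the square root by $1$ changes the integral by at most $\int_{-j}^j\frac{\cosh u}{\cosh j}\,du\le2$. Hence $|\widehat\kappa_j(\lambda)-\widehat\kappa_{j-1}(\lambda)|\ll1$ for all real $\lambda$.

Define
$$D_jf(z)=\int_{G_0}(\kappa_j-\kappa_{j-1})(s)\Big(f(zs)-\int f\Big)\,ds.$$
Temperedness gives $\|D_j\|_{2\to2}\ll1$. Since $\|\kappa_j\|_1\asymp e^{j/2}$, we also have $\|D_j\|_{\infty\to\infty}\ll e^{j/2}$. By the Riesz–Thorin theorem, $\|D_j\|_{4\to4}\ll e^{j/4}$. Finally,
$$M_rf-\int f=\|\kappa_r\|_1^{-1}\sum_{j=1}^rD_jf,$$
and summing the geometric series proves the lemma. ∎

For a Borel set $E\subset X$, an integer $r\ge1$ and $T=e^r$, define
$$\mathcal N_rE(z)=\sup_{k\in K}\ \frac1{2T}\int_{-T}^T1_E(zku_t)\,dt.$$

**Proposition 3.2.** *If $E,E^+$ are Borel sets with $EB_1\subset E^+$, then $\|\mathcal N_rE\|_4\ll\mu(E^+)^{1/4}$, uniformly in $r$.*

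*Proof.* Let $f=1_{E^+}$ and $f_r=M_{r+4}f-\mu(E^+)$. Fix $z$ and $k$, and put
$$J=\{t\in[-T,T]:zku_t\in E\},\qquad\Sigma=\{s\in G_0:\ s\cdot i=t+iy,\ t\in J,\ 1\le y\le2\}.$$
Then $|\Sigma|=|J|/2$. Each $s\in\Sigma$ lies in $u_tB_1$ for some $t\in J$, so $f(zks)=1$ on $\Sigma$.

Let $a_r$ be the positive diagonal matrix with $a_r\cdot i=iT$. For $|t|\le T$,
$$\cosh d(t+i,iT)=\frac{t^2+T^2+1}{2T}\le2\cosh r\le\cosh(r+2).$$
Therefore $\Sigma\subset a_rB_{r+3}\subset a_rs'B_{r+4}$ for every $s'\in B_1$. As $|B_{r+4}|\asymp T$, it follows that
$$\frac{|J|}{2T}\ll M_{r+4}f(zka_rs')\le\mu(E^+)+|f_r(zka_rs')|.$$

Take the $L^4$ mean over $s'\in B_1$, and use $ka_rB_1\subset B_{r+1}$. The resulting bound does not depend on $k$, so
$$\mathcal N_rE(z)\ll\mu(E^+)+\Big(\int_{B_{r+1}}|f_r(zs)|^4\,ds\Big)^{1/4}.$$
The $L^4(X)$ norm of the last term is $|B_{r+1}|^{1/4}\|f_r\|_4$. By Lemma 3.1 this is $\ll e^{r/4}e^{-r/4}\mu(E^+)^{1/4}$. ∎

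## 4. Averaging along random transvections

In this section and the next, $n\ge3$, $V=\mathbb R^n$, $G=\mathrm{SL}_n(\mathbb R)$ and $X=\Gamma\backslash G$. Let $E_{ij}$ denote the matrix units. Embed $G_0$ in $G$ using coordinates $2$ and $3$. Thus $G_0$ fixes $e_1$, and $u_t=\exp(tE_{23})$.

Proposition 3.2 applies to $X$, by the following classical argument (compare [HT, Chapter V]). The group $G_0$ normalizes $\{1+aE_{12}+bE_{13}\}\cong\mathbb R^2$, which has no nonzero fixed vector in $L^2_0(X)$ by Moore's theorem. Also, $G_0$ is transitive on the nontrivial characters of this group, with abelian stabilizers. By Mackey's imprimitivity theorem, the representation of $G_0$ on $L^2_0(X)$ is induced from an abelian subgroup. Hence it is tempered.

For $w\in V$ and $\xi\in V^*$, let $w\otimes\xi$ be the map $y\mapsto\xi(y)w$. For a plane $W\subset V$, put
$$\mathcal T_W=\{w\otimes\xi:\ \xi|_W=0,\ \xi(w)=0\}.$$
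If $N\in\mathcal T_W$, then $N^2=0$ and $e^{tN}=1+tN$ fixes $W$ pointwise.

Let $\theta_W$ be the law of $w\otimes\xi$, where $\xi$ is a standard Gaussian vector in the annihilator $W^\perp$ and then $w$ is a standard Gaussian vector in $\ker\xi$.

Let $\lambda$ be a probability measure on $V\times V$ with absolutely continuous marginals. Choose in a Borel way a plane $W(x,x')$ containing $x$ and $x'$. Let $\mathbb P$ be the law of $(x,x',N)$, where $(x,x')$ has law $\lambda$ and $N$ has conditional law $\theta_{W(x,x')}$. Write $\mathbb E$ for its expectation.

Fix $\psi\in C_c(G)$ with $\psi\ge0$, and put $C_\psi=\sup_g\sum_{\gamma\in\Gamma}\psi(\gamma g)<\infty$. For integers $r\ge1$ and $T=e^r$, define a finite measure $\nu_r$ on $V\times V$ by
$$\int\Phi\,d\nu_r=\mathbb E\Big[\frac1{2T}\int_{-T}^T\sum_{\gamma\in\Gamma}\psi(\gamma e^{tN})\,\Phi(\gamma x,\gamma x')\,dt\Big].\tag{4.1}$$

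**Proposition 4.1.** *For each $\eta>0$ there is $\delta>0$ such that every open set $O\subset V$ with $\operatorname{Leb}(O)<\delta$ satisfies*
$$\nu_r(O\times V)+\nu_r(V\times O)<\eta\qquad\text{for all }r.$$

*Proof.* The hypotheses on $x$ and $x'$ are symmetric, so it suffices to treat the first term. It equals $\mathbb E\,\Theta_{O,r}$, where
$$\Theta_{O,r}(x,N)=\frac1{2T}\int_{-T}^T\sum_\gamma\psi(\gamma e^{tN})1_O(\gamma x)\,dt\ \le C_\psi.$$
It is enough to show that $\Theta_{O_j,r_j}\to0$ in $\mathbb P$-probability whenever $\operatorname{Leb}(O_j)\to0$, with $r_j$ arbitrary. For this we may replace $\mathbb P$ by any probability measure $\mathbb P'$ with respect to which $\mathbb P$ is absolutely continuous.

*Step 1: definition of $\mathbb P'$.* Choose a Borel map $\sigma:V\setminus\{0\}\to G$ with $\sigma(x)e_1=x$. Let $(x,x')$ have law $\lambda$. Write $W=W(x,x')$, and choose $x''\in W\setminus\mathbb Rx$ in a Borel way.

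Let $h\in\operatorname{Stab}_G(e_1)$ be independent of $(x,x')$, with law equivalent to Haar measure. Put $g_0=\sigma(x)h$. Since the law of $x$ is absolutely continuous, so is the law of $g_0$ on $G$.

Put $y=g_0^{-1}x''$. Almost surely $(y_2,y_3)\neq(0,0)$. Let $k\in K$ be the rotation taking $e_2$ to a positive multiple of $y_2e_2+y_3e_3$. Set
$$g=g_0k,\qquad N=\pm\,gE_{23}g^{-1},$$
with an independent fair sign. Both $g^{-1}x=e_1$ and $g^{-1}x''$ have third coordinate zero, so $N\in\mathcal T_W$. Let $\mathbb P'$ be the law of this triple $(x,x',N)$.

*Step 2: $\mathbb P$ is absolutely continuous with respect to $\mathbb P'$.* Fix $(x,x')$. The set
$$\mathcal T^\circ=\{w\otimes\xi\in\mathcal T_W:\ \xi\ne0,\ w\notin\mathbb Rx\}$$
is a smooth manifold, and $\theta_W$ is an absolutely continuous probability measure on it. The map $(h,\pm)\mapsto N$ is smooth on the open set where $(y_2,y_3)\ne(0,0)$, and takes values in $\mathcal T^\circ$.

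We check that it is onto. Given $w\otimes\xi\in\mathcal T^\circ$, choose a basis $x,w,b_4,\dots,b_n$ of $\ker\xi$ in which $x''$ has nonzero $w$-coordinate. This is possible because $w$ and $x''$ are both nonzero in $\ker\xi/\mathbb Rx$. Choose $b_3$ with $\xi(b_3)=1$, and let $g_0$ have columns
$$x,\quad aw,\quad\epsilon ab_3,\quad b_4,\ \dots,\ b_n.$$
Choose $|a|$ and $\epsilon=\pm1$ so that $\det g_0=1$. Then choose the sign of $a$ so that $y_2>0$. Since $y_3=0$, we get $k=1$ and $gE_{23}g^{-1}=\epsilon\,w\otimes\xi$. So the map is onto.

By Sard's theorem, almost every point of $\mathcal T^\circ$ is the image of a point at which the map is a submersion. Hence sets of positive measure have preimages of positive measure. This proves the absolute continuity for each $(x,x')$, and so for the joint laws.

*Step 3: the estimate under $\mathbb P'$.* Let $C\subset G$ be compact with $CK=C$, and put $C'=(\operatorname{supp}\psi)\,C$. Let $E$ and $E^+$ be the images in $X$ of the sets
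$$\{g'\in C':g'e_1\in O\}\qquad\text{and}\qquad\{g'\in C'B_1:g'e_1\in O\}.$$
Since $G_0$ fixes $e_1$, we have $EB_1\subset E^+$. Since $g'\mapsto g'e_1$ is a submersion, $\mu(E^+)\le c\operatorname{Leb}(O)$, with $c$ depending only on $C$ and $\psi$.

Suppose $g_0\in C$, so that $g\in C$. If $\psi(\gamma e^{tN})1_O(\gamma x)\ne0$, then the element $\gamma e^{tN}g=\gamma gu_{\pm t}$ lies in $C'$ and sends $e_1$ to $\gamma x\in O$. So $\Gamma g_0ku_{\pm t}\in E$. It follows that
$$\Theta_{O,r}(x,N)\le C_\psi\,\mathcal N_rE(\Gamma g_0)\qquad\text{on the event }\{g_0\in C\}.$$

By Proposition 3.2, $\mathcal N_rE\to0$ in $\mu$-measure as $\operatorname{Leb}(O)\to0$, uniformly in $r$. The law of $\Gamma g_0$ is absolutely continuous, and $C$ can be chosen so that $g_0\in C$ with probability arbitrarily close to $1$. This gives the required convergence in probability. ∎

## 5. Proof of Theorem B

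We use two theorems of Ratner.

**Equidistribution** [R2]. For every nilpotent $N\in\mathfrak{sl}_n(\mathbb R)$ there is a closed connected subgroup $F=F(N)$ containing $e^{\mathbb RN}$ with the following properties. The orbit $\Gamma\backslash\Gamma F$ is closed and carries an $F$-invariant probability measure $\mu_F$, which is ergodic for $e^{\mathbb RN}$. For every $f\in C_c(X)$,
$$\frac1{2T}\int_{-T}^Tf(\Gamma e^{tN})\,dt\longrightarrow\int f\,d\mu_F .$$

**Countability** [R1, Theorem 1.1]. Only countably many subgroups $F$ arise in this way.

For a subspace $Z\subset V$, let $G_Z$ be its pointwise stabilizer in $G$.

**Lemma 5.1.** *For $\mathbb P$-almost every $(x,x',N)$ there is an $F(N)$-invariant subspace $Z\subset W(x,x')$ such that $G_Z\subset F(N)$ and $x,x'\notin Z$.*

*Proof.* First, a linear subspace of $\operatorname{End}V$ of positive $\theta_W$-measure contains $\mathcal T_W$. Indeed, let $\ell$ be a linear functional vanishing on the subspace. For a set of $\xi\in W^\perp$ of positive measure, the functional $w\mapsto\ell(w\otimes\xi)$ vanishes on $\ker\xi$. In other words, $\ell(\,\cdot\otimes\xi)\wedge\xi=0$. This equation is polynomial in $\xi$, so it holds on all of $W^\perp$. Hence $\ell$ vanishes on $\mathcal T_W$.

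Since $N\in\operatorname{Lie}F(N)$, countability now shows that $\mathcal T_W\subset\operatorname{Lie}F(N)$ almost surely.

Next, for any subgroup $F<G$ put
$$\Xi(F)=\{\xi\in V^*:\ 1+w\otimes\xi\in F\text{ for all }w\in\ker\xi\}.$$
This set is $F$-invariant and closed under scalar multiplication. If $\xi,\xi'\in\Xi(F)$ are independent, choose $w\in\ker\xi$ with $\xi'(w)=1$. Then
$$\xi'+\xi=\xi'\circ(1+w\otimes\xi)\in\Xi(F).$$
So $\Xi(F)$ is a linear subspace. Let $Z(F)\subset V$ be its annihilator, which is $F$-invariant.

Take a basis of $V$ whose first $\dim Z(F)$ vectors span $Z(F)$. In this basis $F$ contains all the matrices $1+tE_{ij}$ with $j>\dim Z(F)$ and $i\ne j$. These generate $G_{Z(F)}$.

Almost surely $W^\perp\subset\Xi(F(N))$, so $Z(F(N))\subset W$. Finally, the proper subspaces of the form $Z(F(N))$ form a countable family. By absolute continuity, $x$ and $x'$ almost surely lie in none of them. ∎

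**Proposition 5.2.** *Let $p,p':V\to Y$ be $\Gamma$-maps. Let $\lambda$ be a probability measure with absolutely continuous marginals, carried by*
$$R=\{(x,x'):p(x)=p'(x')\}.$$
*Then for $\lambda$-almost every $(x,x')$ there is a dilation $d$ such that $d(x)=x'$ and $p=p'\circ d$ almost everywhere.*

*Proof.* Form $\mathbb P$ and $\nu_r$ as in Section 4. Since $R$ is $\Gamma$-invariant, every $\nu_r$ is carried by $R$.

*Step 1: the limit of $\nu_r$.* For a bounded Borel function $\Phi$ on $V\times V$, put
$$\Psi_{x,x'}(\Gamma g)=\sum_\gamma\psi(\gamma g)\,\Phi(\gamma gx,\gamma gx').$$
This function is bounded by $C_\psi\|\Phi\|_\infty$, and it lies in $C_c(X)$ if $\Phi$ is continuous. Because $e^{tN}$ fixes $x$ and $x'$, the sum in (4.1) equals $\Psi_{x,x'}(\Gamma e^{tN})$. By equidistribution and dominated convergence, $\nu_r$ converges weakly to the measure $\nu_\infty$ given by
$$\int\Phi\,d\nu_\infty=\mathbb E\int\Psi_{x,x'}\,d\mu_{F(N)}.\tag{5.1}$$
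Here $N\mapsto\mu_{F(N)}$ is Borel, being a pointwise limit of Borel maps.

*Step 2: $\nu_\infty$ is carried by $R$.* Given $\eta>0$, take $\delta$ from Proposition 4.1. By Lusin's theorem there is an open set $O$ with $\operatorname{Leb}(O)<\delta$ such that $p$ and $p'$ are continuous on $V\setminus O$. The set $R\cap(V\setminus O)^2$ is closed. Its complement is open and has $\nu_r$-measure less than $\eta$ for all $r$. By weak convergence, this complement has $\nu_\infty$-measure at most $\eta$. As $\eta$ is arbitrary, $\nu_\infty(R^c)=0$.

Now apply (5.1) to $\Phi=1_{R^c}$, for a sequence of functions $\psi$ whose sets of positivity cover $G$. We obtain that, for $\mathbb P$-almost every $(x,x',N)$,
$$p(fx)=p'(fx')\quad\text{for Haar-almost every }f\in F(N).\tag{5.2}$$

*Step 3: the dilation.* Fix a triple satisfying (5.2) and Lemma 5.1, and write $F=F(N)$. Since $x\in W\setminus Z$, we have $\dim Z\le1$.

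Suppose first that $x$ and $x'$ are independent modulo $Z$. Then $Z=0$ and $F=G$. As $n\ge3$, the $G$-orbit of $(x,x')$ is open and conull in $V\times V$. So (5.2) says that $p$ and $p'$ are almost everywhere equal to the same constant. The translation by $x'-x$ is then the required dilation.

Otherwise $x'=ax+b$ with $b\in Z$, and $a\ne0$ because $x'\notin Z$. By (5.2) and Fubini's theorem, for almost every $f\in F$ we have $p(hfx)=p'(hfx')$ for almost every $h\in G_Z$. Since $fZ=Z$,
$$fx\notin Z\qquad\text{and}\qquad hfx'=a\,hfx+fb.$$
The group $G_Z$ is transitive on $V\setminus Z$, because $n-\dim Z\ge2$. Therefore, for almost every $f\in F$,
$$p(y)=p'(ay+fb)\quad\text{for a.e. }y\in V.$$
Let $f\to e$ through such elements. By continuity of translation in $L^1_{\rm loc}(V)$, we get $p(y)=p'(ay+b)$ almost everywhere. Take $d(y)=ay+b$. ∎

*Proof of Theorem B.* Let $D$ be the group of dilations $d$ with $p\circ d=p$ almost everywhere. It is closed and normalized by $\Gamma$. Its translations form a closed $\Gamma$-invariant subgroup $\Lambda<V$. By the Borel density theorem, $\Gamma$ is irreducible on $V$. Applying this to the identity component and to the span of $\Lambda$, we see that $\Lambda$ is $V$, $\{0\}$, or a lattice.

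* If $\Lambda=V$, then $p$ is essentially constant. This is case 1, and we set it aside.
* If $\Lambda=\{0\}$, then $D$ embeds in $\mathbb R^\times$ and is abelian. If $D$ is nontrivial, the unique fixed point of a nontrivial element is the unique common fixed point of $D$. This point is fixed by $\Gamma$, so it is $0$. Thus $D$ is a closed group of scalars, and its orbits are as in case 2.
* If $\Lambda$ is a lattice, the linear parts of elements of $D$ preserve $\Lambda$, so they are $\pm1$. Either $D=\Lambda$, or $D$ is generated by $\Lambda$ and a map $x\mapsto c-x$. In the latter case $\gamma c-c\in\Lambda$ for all $\gamma\in\Gamma$, since $\Gamma$ normalizes $D$. The orbits are as in cases 3 and 4.

In cases 2–4 the group $D$ acts properly, after removing the origin in case 2. So the quotient map $\pi:V\to V/D$ is a $\Gamma$-map to a standard Borel space. This also shows that all the listed relations occur. By [Z, B.5], $p$ agrees almost everywhere with a function of $\pi$.

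Conversely, let $\beta$ be a probability measure equivalent to Lebesgue measure, and disintegrate it over $p$ as $\beta=\int\beta_y\,d(p_*\beta)(y)$. Apply Proposition 5.2 with $p'=p$ and
$$\lambda=\int\beta_y\otimes\beta_y\,d(p_*\beta)(y).$$
It gives $\pi(x)=\pi(x')$ for $\lambda$-almost every pair. So $\pi_*\beta_y$ is a point mass for almost every $y$, and $\pi$ agrees almost everywhere with a function of $p$. Thus $p$ and $\pi$ have the same fibres on a conull set.

For the last assertion, choose a probability measure $\zeta$ on $Y$ that is absolutely continuous with respect to both $p_*\beta$ and $p'_*\beta$. Let $\beta'_y$ be the disintegration of $\beta$ over $p'$. Apply Proposition 5.2 to $\lambda=\int\beta_y\otimes\beta'_y\,d\zeta(y)$. ∎

*Proof of Corollary C.* Cases 1 and 2 are $G$-invariant. Cases 3 and 4 occur only if $\Gamma$ preserves a lattice in $V$, and hence is conjugate into $\mathrm{SL}_n(\mathbb Z)$. The additive span of $\mathrm{SL}_n(\mathbb Z)$ is the full ring of integer matrices, so its invariant lattices are the $t\mathbb Z^n$. The elementary matrices show that its only fixed point on $\mathbb R^n/t\mathbb Z^n$ is $0$. ∎

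## 6. The hypotheses cannot be dropped

The diagonal and upper unipotent subgroups of $\mathrm{SL}_2(\mathbb R)$ satisfy the hypotheses of [BFGW]. The following variant of an example in [BFGW, §8] shows that the conclusion of Theorem A fails for both. In particular, Theorem B fails for $n=2$.

Let $\Gamma<G=\mathrm{SL}_2(\mathbb R)$ be a lift of the fundamental group of a closed orientable hyperbolic surface. Let $\Delta\ne1$ be the kernel of a surjection from $\Gamma$ to the free group of rank two. A non-amenable regular cover carries nonconstant bounded harmonic functions [LS]. So $\Delta$ is not ergodic on the circle $G/P$, where $P$ is the upper triangular group. Let $\pi:G/P\to Y$ be the map to the space of $\Delta$-ergodic components. It is a nonconstant $\Gamma$-map, and it is $\Delta$-invariant.

We claim that $\pi$ is injective on no set $A$ of positive measure. Otherwise it is injective on every $\gamma A$. The harmonic extension of $1_A$ has supremum $1$. By Harnack's inequality and cocompactness of $\Gamma$, the sets $\gamma A$ therefore have measure arbitrarily close to full. So for a fixed $\gamma_0\in\Delta\setminus\{1\}$, some set $\gamma A\cap\gamma_0^{-1}\gamma A$ has positive measure. On this set $\pi(\gamma_0x)=\pi(x)$ forces $\gamma_0x=x$, which is impossible.

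Now let $H\subset P$ be closed, and let $p$ be the composition $G/H\to G/P\to Y$. Suppose that $p$ factors through an essentially countable-to-one map on some $G/L$. Since $P$ is maximal and $p$ is nonconstant, $L\subset P$. The map $G/L\to G/P\to Y$ is then injective on a compact set of positive measure. The image of that set in $G/P$ has positive measure, and $\pi$ is injective on it. This contradicts the claim.
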